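# Essential enhancements of oriented percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** An enhancement of a percolation model is a local rule that adds connections around a random set of active sites. It is essential if it can create a doubly infinite path. The Aizenman–Grimmett method is the standard way to show that such a rule lowers the critical probability, but it breaks down when edges are oriented.

We prove that every essential enhancement strictly lowers the critical probability of oriented site or bond percolation, in every dimension and for every finite neighbourhood. For monotone rules that respect the direction of time, the condition is also necessary. On the nearest-neighbour lattice, again in every dimension, the strict inequality persists when the enhancement acts only on a sparse random set of time layers, so that correlations do not decay. The main idea is to compare the system with the one obtained by deleting a slab of time.

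## 1 Introduction

### 1.1 Enhanced oriented percolation

One expects that adding useful connections to a percolation model strictly lowers its critical probability. Aizenman and Grimmett [2] made this precise for unoriented lattices through the notion of an essential enhancement. For oriented percolation there has been no corresponding theorem, and strict inequalities have been proved one model at a time. The study of Catalan percolation by Archer, Hartarsky, Kolesnik, Olesker-Taylor, Schapira and Valesin [4], which is our starting point, is a recent example.

Fix $d\ge2$ and a finite set $\mathcal N\subset\mathbb Z^d$ that generates the group $\mathbb Z^d$ and lies in an open half-space. Fix a homomorphism $t:\mathbb Z^d\to\mathbb Z$ that is positive on $\mathcal N$, and call $t(z)$ the *level* of $z$. The *nearest-neighbour* case is $\mathcal N=\{\mathbf e_1,\dots,\mathbf e_d\}$ with $t(z)=z_1+\dots+z_d$.

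The *bonds* are the oriented edges $(z,z+v)$ with $v\in\mathcal N$, and paths always follow orientations. In the bond model, bonds are open independently with probability $p$. In the site model, sites are open independently with probability $p$, and a bond is open when its tail is. We treat both models at once. We call the underlying Bernoulli variables simply *variables*, and regard each as located at the tail of the bonds it governs. The critical probability is $p_{\rm c}\in(0,1)$.

An *enhancement* consists of a finite set $W\subset\mathbb Z^d$ containing $0$ and a rule $\mathcal E$. The rule assigns to each configuration $\omega$ a set $\mathcal E(\omega)\subset W\times W$ of oriented edges, depending only on the variables in $W$. *Activating* a site $z$ adds the edges $z+\mathcal E(\omega-z)$ to the open bonds. Added edges need not be bonds. Opening a site amounts to adding the bonds that leave it.

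The enhancement is *essential* if some configuration has no doubly infinite self-avoiding path, but acquires one when a finite set of sites is activated. This is weaker than the condition of [2], where a single site is activated.

**Theorem 1.** *If an essential enhancement is activated at each site independently with positive probability, then the enhanced model percolates at some $p<p_{\rm c}$.*

Theorem 2 below is a more complete statement, which also allows strongly dependent activation. Let $(\xi_n)_{n\in\mathbb Z}$ and $(\zeta_z)_{z\in\mathbb Z^d}$ be independent Bernoulli variables with parameters $q$ and $s$, independent of $\omega$. Activate $z$ when $\xi_{t(z)}\zeta_z=1$. Thus $q=1$ gives independent activation, while for $s=1$ each layer is activated as a whole or not at all. Set
$$
p_{\rm c}(q,s)=\inf\{p:\ \mathbb P_{p,q,s}(0\text{ reaches infinitely many sites})>0\}.
$$

### 1.2 Strict inequalities in oriented percolation

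The method of [2] bounds the derivative of a connection probability in $p$ by its derivative in $s$. It does so by rerouting a path near a pivotal site, so that the path has to use the enhancement. The rerouting is delicate even without orientation; see Balister, Bollobás and Riordan [5]. With orientation it can be impossible. For instance, a nearest-neighbour path that runs along a coordinate axis is the only path between its endpoints.

In the plane one can use edge speeds instead (see Durrett [12]). This is the approach of Andjel and Rolla [3] for a boundary enhancement of the contact process, and of Terra [18] for additional diagonal bonds. In higher dimensions, coupling arguments cover particular perturbations. De Lima, Ungaretti and Vares [16] prove strict monotonicity in the dimension. Bethuelsen and Mönch [6] treat changes of the edge probabilities in independent bond models, including directed ones. These works do not cover general local rules.

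Activation with non-decaying correlations was studied by Duminil-Copin, Hilário, Kozma and Sidoravicius [9] for unoriented planar percolation. In the oriented plane, [4, Theorem 5] gives a strict inequality for edges of length two opened along random rows. Leproult and Vares [15] adapt that proof to the layered model of Kesten, Sidoravicius and Vares [14]. They show that critical oriented percolation on $\mathbb Z^2$ percolates once a positive density of its layers is made supercritical. Both [4] and [15] rely on edge speeds and on the box-crossing property of Duminil-Copin, Tassion and Teixeira [11], and so on planarity.

### 1.3 Main results

Call an enhancement *monotone* if $\mathcal E(\omega)$ is increasing in $\omega$, and *forward* if every added edge increases the level.

**Theorem 2.** *Consider oriented site or bond percolation in any dimension $d\ge2$, and let $q,s\in(0,1]$.*

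*(a) If the enhancement is essential, with $f$ activated sites in the definition, then $p_{\rm c}(1,s)\le p_{\rm c}-cs^f$, where $c>0$ does not depend on $s$.*

*(b) If the enhancement is monotone, forward and not essential, then $p_{\rm c}(q,s)=p_{\rm c}$.*

*(c) In the nearest-neighbour case, if the enhancement is essential, then $p_{\rm c}(q,s)<p_{\rm c}$.*

No monotonicity is assumed in (a) and (c), and the proofs give percolation for all $p$ in an interval $[p_{\rm c}-\varepsilon,1]$. Together, (a) and (b) characterise the monotone forward rules that move the critical point. Here are three applications to the site model.

1. *The critical probability is strictly decreasing in the neighbourhood.* Take $w\notin\mathcal N$ with $t(w)>0$, and add the edge $(0,w)$ when $0$ is open. To see that this rule is essential, take $v\in\mathcal N$ of maximal level and open only the sites $-iv$ and $w+iv$, for $i\ge0$.
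2. *Cooperation helps.* In the nearest-neighbour case, the rule that opens a site when all $d$ of its predecessors are open is essential, so (a) and (c) apply to it.
3. *Sparse supercritical layers compensate for slightly subcritical ones.* In the nearest-neighbour case, give each layer independently the parameter $p_G>p_{\rm c}$ with probability $q>0$, and $p_B$ otherwise. Then percolation occurs for some $p_B<p_{\rm c}$. This is (c) for the rule that opens the active site, with $s=p_G-p_{\rm c}$. It extends the theorem of [15] to all dimensions.

The rows in [4] are parallel to a coordinate axis, whereas our layers are those of [14, 15]. So (c) is an analogue of [4, Theorem 5] for all dimensions and all essential rules, but does not literally contain it.

We outline the proofs in Section 2. Section 3 contains the common setup, Section 4 proves (a) and (b), and Section 5 proves (c). A crossing estimate needed only for (c) is proved in Appendix A.

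## 2 Outline of the proofs

**Step 1** (Blocks). We cut time into blocks of bounded height, and keep only one effect of the enhancement. Where a certain local pattern appears, a *mark* creates a vertical shortcut across the block.

**Step 2** (Contacts). Fix two consecutive blocks. Let $A$ be the set reached from the origin below them, and $B$ the set leading to the target above them. An *$i$-contact* is a pair in $A\times B$ that could be joined through $i$ blocks. The derivative in $p$ is controlled by the number of 2-contacts. Some of these lie in extreme directions and cannot be rerouted. A 1-contact can always be rerouted, because it leaves one block free for a shortcut.

**Step 3** (Deleting a block). Suppose that there are far more 2-contacts than 1-contacts. Then deleting one of the two blocks makes a connection from $A$ to $B$ much more likely to fail. On average, however, deleting a block cannot hurt, since it is easier to survive for $n-1$ blocks than for $n$. This bounds the 2-contacts by the 1-contacts on average, and proves (a).

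**Step 4** (Trading the layers). Switching on a layer gains at most one connection, however many contacts it contains, so the inequality of Step 3 is no longer enough. We show that the active layers can be traded for an increase of $p$ by $\varepsilon$, together with occasional steps that replace each reached point by a large ball. The price is a density $\exp(-c/\sqrt\varepsilon)$ of steps that delete points.

**Step 5** (Renormalisation). At $p_{\rm c}+\varepsilon$, long tubes of radius polynomial in $1/\varepsilon$ are likely to be crossed. The large balls glue crossings of neighbouring tubes, which replaces planarity. Deletions are very rare at this scale. As in [4], we conclude with the theorem of Hilário, Sá, Sanchis and Teixeira [13] on geometric defects.

The plan of combining a quantitative enhancement bound, a correlation length bound and a result on sparse disorder goes back to [9]. Absorbing a small error in an interpolation by varying another parameter is in the spirit of [8].

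## 3 Reduction to blocks

In this section the enhancement is essential. We restrict $p$ to a compact interval $I\subset(0,1)$ with $p_{\rm c}$ in its interior. The positive constants $c,C$ may change from line to line, and depend only on the model, the enhancement and $I$.

Let $k=\max_{v\in\mathcal N}t(v)$ and $\mathbf e=\sum_{v\in\mathcal N}v$. We think of $\mathbf e$ as vertical, and call
$$
\bar z=z-\frac{t(z)}{t(\mathbf e)}\,\mathbf e
$$
the *position* of $z$. Distances between sites always refer to their positions. We scale the Euclidean norm so that $|\bar v|\le1$ on $\mathcal N$; no scaling is needed in the nearest-neighbour case. Every $z\in\mathbb Z^d$ is an integer combination of elements of $\mathcal N$, so
$$
z+m\mathbf e\ \text{ is a sum of elements of }\mathcal N\text{ for all large }m. \tag{1}
$$

### 3.1 Shortcuts

**Lemma 3.** *There exist $m\ge1$, a configuration $\sigma$ with a finite, positive number of open variables, and a set $F$ of $f$ sites such that, with $h=m\mathbf e$ and $H=t(h)$:*

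*(i) the open variables of $\sigma$ and the set $F+W$ lie in the levels $[0,H-k]$;*

*(ii) no open path of $\sigma$ goes from a level below $k$ to a level above $H-k$;*

*(iii) when $F$ is activated in $\sigma$, there is a path from $0$ to $h$.*

*Proof.* Take a configuration $\omega$, an activated set $F_0$ and a doubly infinite path $\gamma$ from the definition of an essential enhancement. All but finitely many edges of $\gamma$ are open bonds, so the level tends to $-\infty$ and $+\infty$ along its two ends. Close every variable that lies outside $F_0+W$ and is not used by $\gamma$. This preserves $\gamma$ and the added edges, and leaves finitely many open variables on each level.

Without activation there is no doubly infinite open path. By König's lemma, there is therefore an $n$ such that no open path goes from a level at most $-n$ to a level at least $n$. Enlarge $n$ so that $F_0+W$ lies in the levels $(-n,n)$.

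Choose $a,b\in\gamma$ with $t(a)\le-n-k$ and $t(b)\ge n$. Only added edges can fail to increase the level. Hence $a$ precedes $b$, and the part of $\gamma$ between them stays in the levels $[t(a),t(b))$ until it reaches $b$. Close all variables outside these levels. Then open a path from $b$ to $a+h$ whose last step increases the level by $k$. By (1), this is possible for large $m$.

The newly opened variables have level at least $n$, so there is still no open path from a level at most $-n$ to a level at least $n$. Translating everything by $-a$ gives $\sigma$ and $F$. ∎

Let $\mathbb L=\{z:0\le t(z)<k\}$. *Block* $j\ge0$ consists of the variables at the levels $[jH,(j+1)H)$, together with a set of *marked* points of $\mathbb L$. We describe block $0$; the others are treated in the same way after translation by $jh$.

For $x,y\in\mathbb L$, a *crossing* from $x$ to $y$ is an open path from $x$ to $y+h$ that uses only variables of the block. Its sites are within distance $H$ of one another. Fix $D$ such that $F+W$ and the open variables of $\sigma$ are within distance $D-4H$ of $0$. Let $Q_x$ be the set of variables of the block within distance $D$ of $x$. Call $x\in\mathbb L$ *ready* if $\omega$ agrees with $x+\sigma$ on $Q_x$. Then
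$$
\text{if $x$ is ready, no crossing uses a variable of }Q_x. \tag{2}
$$
Indeed, such a crossing would come within $D-4H$ of $x$, so all its variables would lie in $Q_x$. It would then be open in $x+\sigma$, contrary to (ii).

The block *joins* $x$ to $y$ if there is a crossing from $x$ to $y$, or if $y=x$ and $x$ is ready and marked. We call the latter a *shortcut*. Joining through several consecutive blocks is defined by composition.

We now produce marks from the activation. Couple the $\zeta_z$ with independent Bernoulli variables $(\zeta_z^y)_{z\in\mathbb Z^d,\,y\in F}$ of parameter $s/(2f)$, so that $\zeta_z\ge\max_y\zeta_z^y$. Say that block $j$ is *on* if $\xi_n=1$ for all its $H$ levels. In a block that is on, mark $x$ if $\zeta^y_{x+jh+y}=1$ for all $y\in F$. Other blocks have no marks.

Blocks are then on independently with probability $q^H$. In those that are on, points are marked independently with probability
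$$
r_0=(s/2f)^f\le1/2 .
$$
By (i) and (iii), every shortcut is realised by a path of the enhanced model. It therefore suffices to show that, with positive probability, $0$ is joined to $\mathbb L$ through any number of blocks.

### 3.2 Contacts

Consider $i\in\{1,2\}$ consecutive blocks, in which points are marked independently with probability $r\in[0,1/2]$. Let $A,B\subset\mathbb L$, with $A$ finite. Let $u_i=u_i(A,B)$ be the probability of *failure*, meaning that no point of $A$ is joined to a point of $B$ through these blocks.

A pair $(a,b)\in A\times B$ is an *$i$-contact* if it is joined by crossings when all variables are open. Let $N_i=N_i(A,B)$ be the number of $i$-contacts. The vector $h$ is a sum of steps, the last of which can be taken of level $k$. So a fully open block has a crossing from each $x$ to itself. It follows that only contacts can ever be joined, even with shortcuts.

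**Lemma 4** (Local estimates). *Uniformly in $A$, $B$, $p\in I$ and $r\in[0,1/2]$,*
$$
e^{-CN_i}\le u_i\le e^{-cN_i}, \tag{3}
$$
$$
|\partial_pu_i|\le CN_iu_i, \tag{4}
$$
$$
-\partial_ru_2\ge cN_1u_2,\qquad -\partial_ru_1\ge c\,|A\cap B|\,u_1. \tag{5}
$$

*Proof.* Whether a contact $(a,b)$ is joined depends only on the variables and marks within distance $D+2H$ of $a$. So failure depends on at most $CN_i$ variables. Each contributes at most $u_i/(p(1-p))$ to $|\partial_pu_i|$, which gives (4).

If all these variables are closed, then the first point of a contact is not ready and starts no crossing. This gives the lower bound in (3). For the upper bound, choose at least $cN_i$ contacts whose first points are more than $2(D+2H)$ apart. They are joined independently, each with probability at least $p^{2H}$.

For (5), fix a 1-contact $(a,x)$ and a failing configuration of two blocks. Modify it as follows:

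- remove all marks within distance $2D$ of $x$, in both blocks;
- open a fixed crossing from $a$ to $x$ in the first block;
- change the variables of $Q_x$ in the second block so that $x$ is ready.

We claim that the new configuration still fails. Readiness changes only within distance $2D$ of $x$, so there is no new shortcut. By (2), there is no new crossing of the second block. A new crossing of the first block ends within distance $2H$ of $x$. In the second block its endpoint is unmarked and, by (2), starts no crossing. This proves the claim.

Marking $x$ in the second block now joins $a$ to $x$, so this mark is pivotal. We have prescribed boundedly many variables and the absence of boundedly many marks. Hence the mark is pivotal with probability at least $cu_2$. Failure is decreasing in the marks, and each $x$ belongs to at most $C$ contacts. Russo's formula gives the first inequality in (5).

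For the second inequality, take $x\in A\cap B$ and make the same modification without the first block. ∎

## 4 Independent activation, $p_{\rm c}(1,s)<p_{\rm c}$

### 4.1 Deleting a block

Let all blocks be on, with mark probability $r$. Let $\theta_n(p,r)$ be the probability that $0$ is joined to some point of $\mathbb L$ through the first $n$ blocks. It is a polynomial in $p$ and $r$.

**Proposition 5.** *For even $n$, $p\in I$ and $r\in[0,1/2]$, we have $|\partial_p\theta_n|\le C\,\partial_r\theta_n$.*

*Proof.* Group the $n$ blocks into consecutive pairs, and fix one pair. Let $A$ be the set of points to which $0$ is joined through the blocks below the pair. Let $B$ be the set of points joined to $\mathbb L$ through the blocks above it. For the first pair $A=\{0\}$, and for the last $B=\mathbb L$.

The blocks are independent and identically distributed. Placing two blocks between $A$ and $B$ gives a system of $n$ blocks, and placing one gives a system of $n-1$ blocks. So
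$$
\mathbb E[u_1(A,B)]=1-\theta_{n-1}\le1-\theta_n=\mathbb E[u_2(A,B)]. \tag{6}
$$
On the other hand, (3) gives, for all $A$ and $B$,
$$
cN_2-CN_1\le\log\frac{u_1}{u_2}\le\frac{u_1-u_2}{u_2}.
$$
Multiply by $u_2$, take expectations and use (6). This yields
$$
\mathbb E[N_2u_2]\le C\,\mathbb E[N_1u_2].
$$
By (4) and (5), it follows that $\mathbb E|\partial_pu_2|\le C\,\mathbb E[-\partial_ru_2]$.

By the product rule, $\partial_p\theta_n$ is the sum of $\mathbb E[-\partial_pu_2]$ over all pairs, and likewise for $\partial_r\theta_n$. Summing over the pairs completes the proof. ∎

*Proof of Theorem 2(a) and Theorem 1.* Let $\varepsilon=cr_0$, with $c$ so small that $[p_{\rm c}-\varepsilon,p_{\rm c}+\varepsilon]\subset I$ and $2C\varepsilon\le r_0$, where $C$ is the constant of Proposition 5. Let $p_0\in[p_{\rm c}-\varepsilon,p_{\rm c}]$. For even $n$, the function $\theta_n$ is non-increasing along the segment from $(p_0,r_0)$ to $(p_{\rm c}+\varepsilon,0)$. An infinite open path from $0$ splits into crossings, so
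$$
\theta_n(p_0,r_0)\ge\theta_n(p_{\rm c}+\varepsilon,0)\ge\mathbb P_{p_{\rm c}+\varepsilon}(0\to\infty)>0 .
$$
Letting $n\to\infty$ shows that the enhanced model percolates at $p_0$. ∎

### 4.2 The converse

We use the following classical result on the unenhanced model.

**Theorem 6** (Sharpness [1, 10, 17]). *For $p<p_{\rm c}$, the probability that an open path from $0$ reaches a level at least $n$ decays exponentially in $n$. For $p\ge p_{\rm c}$, we have $\mathbb P_p(0\to\infty)\ge c(p-p_{\rm c})$.*

*Proof of Theorem 2(b).* Let $p<p_{\rm c}$ and activate all sites. Suppose that an enhanced path $\gamma$ from $0$ reaches a level at least $n>k$, and stop it when it first does so. The enhancement is forward, so $\gamma$ has at most $n$ edges. Hence a deterministic box $\Lambda=[-Cn,Cn]^d$ contains $\gamma$, and also $z+W$ for each of the finitely many active sites $z$ that $\gamma$ uses.

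Define $\omega'$ as follows. On the levels $[0,n)$, it equals $\omega$ inside $\Lambda$ and is closed outside. On all other levels it is open. Then $\omega'\ge\omega$ on $\Lambda$. By monotonicity, finitely many activations produce $\gamma$ in $\omega'$, where it extends to a doubly infinite path.

The enhancement is not essential, so $\omega'$ itself has a doubly infinite open path. Therefore $\omega$ has an open path from $\Lambda\cap\{0\le t<k\}$ to a level at least $n$. By Theorem 6 and a union bound, the probability of this tends to $0$. ∎

## 5 Layered activation, $p_{\rm c}(q,s)<p_{\rm c}$

From now on the model is nearest-neighbour. Thus $k=1$, $\mathbf e=(1,\dots,1)$, and $\mathbb L=\{t=0\}$ is a lattice of rank $d-1$. A pair $(a,b)\in A\times B$ is a 1-contact whenever $b-a$ equals $0$ or some $\mathbf e_i-\mathbf e_j$. Constants may now depend on $q$ and $s$, but not on the small parameter $\varepsilon$.

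The following estimate for the unenhanced model is proved in Appendix A.

**Proposition 7** (Crossing tubes). *There is $C_*>0$ with the following property. Put $\ell=\varepsilon^{-C_*}$. At parameter $p_{\rm c}+\varepsilon$, the tube $\{z:|\bar z|\le\ell\}$ contains an open path from level $0$ to level $\lceil\varepsilon^{-3}\ell^{d-1}\rceil$ with probability tending to $1$ as $\varepsilon\to0$.*

### 5.1 Trading the layers

Let $c_1$ be the constant in the upper bound of (3). Put
$$
\lambda=e^{-c_1/2},\qquad \Lambda=\{x\in\mathbb L:|x|\le20d\ell\}.
$$
We evolve a subset $A$ of $\mathbb L$, initially $\{0\}$, by independent steps of the following five types.

| Type | Probability | Effect |
|---|---|---|
| plain block | $(1-\kappa)/2$ | pass through a block without marks |
| marked block | $\kappa/2$ | pass through a block with mark probability $r_0$ |
| thinning | $\beta$ | delete each point independently with probability $\lambda$ |
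| spreading | $\phi$ | replace $A$ by $A+\Lambda$ |
| pause | $1/2-\beta-\phi$ | do nothing |

Each step is a random relation on $\mathbb L$ with a translation-invariant law. Let $\Theta_n(p,\kappa,\beta,\phi)$ be the probability that the set is non-empty after $n$ steps. At $(p,q^H,0,0)$ this is the block model of Section 3.1 with pauses inserted. Put
$$
\beta_0=\exp\big(-c_1/(4\sqrt\varepsilon)\big),\qquad \phi_0=\varepsilon\ell^{1-d}.
$$

**Proposition 8.** *If $\varepsilon$ is small enough, then for all $n$ and all $p_0\in[p_{\rm c}-\varepsilon,p_{\rm c}]$,*
$$
\Theta_n(p_0,q^H,0,0)\ge\Theta_n(p_{\rm c}+\varepsilon,0,\beta_0,\phi_0).
$$

*Proof.* We show that $\Theta_n$ is non-increasing along the segment between these two points. Each derivative of $\Theta_n$ is a sum of contributions from the $n$ steps. Fix one step, and write $\partial^*$ for its contribution.

Let $A$ be the set before this step. Let $B$ be the set of points that would survive all the later steps. These sets are independent, and the law of $B$ is translation invariant. Write $N=N_1(A,B)$, and let $u$ and $u'$ be the values of $u_1(A,B)$ at $r=0$ and $r=r_0$, so that $u'\le u$. Let $O$ be the event $A\cap B\ne\varnothing$. Then
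$$
1-\Theta_n=\mathbb E\Big[\tfrac{1-\kappa}2u+\tfrac\kappa2u'+\beta\lambda^{|A\cap B|}+\phi\,\mathbf 1_{\{(A+\Lambda)\cap B=\varnothing\}}+\big(\tfrac12-\beta-\phi\big)\mathbf 1_{O^c}\Big]. \tag{7}
$$
We express all four derivatives through
$$
G=\mathbb E[u\,\mathbf 1_O],\qquad S=\mathbb P(O^c,\ N\ge1),\qquad T=\mathbb E\big[\lambda^{|A\cap B|}\mathbf 1_O\big].
$$

*Marks and thinning.* Integrating the second inequality of (5) gives $u'\le e^{-cr_0}u$ on $O$. Hence (7) gives
$$
\partial^*_\kappa\Theta_n\ge cG,\qquad \partial^*_\beta\Theta_n=-T. \tag{8}
$$

*Spreading.* The difference set $\Delta=B-A$ has a translation-invariant law, and
$$
\partial^*_\phi\Theta_n=\mathbb P(0\notin\Delta,\ \Delta\cap\Lambda\ne\varnothing).
$$
Every point of $\Lambda$ can be brought to $0$ by steps $\mathbf e_i-\mathbf e_j$ that decrease its norm. So on this event there is $y\in\Lambda\setminus\Delta$ with $y+\mathbf e_i-\mathbf e_j\in\Delta$ for some $i,j$. For $y=0$ this has probability at most $S$. By translation invariance the same holds for every $y$. Therefore
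$$
\partial^*_\phi\Theta_n\le C\ell^{d-1}S. \tag{9}
$$

*The parameter $p$.* By (4), $|\partial_p^*\Theta_n|\le C\,\mathbb E[Nu]$. By (3), $Nu$ is bounded, so the event $O^c$ contributes at most $CS$. The event $O\cap\{N\le\varepsilon^{-1/2}\}$ contributes at most $\varepsilon^{-1/2}G$ to $\mathbb E[Nu]$. If $N>\varepsilon^{-1/2}$, then, since $N\ge|A\cap B|$,
$$
Nu\le Ne^{-c_1N}\le C\beta_0\lambda^N\le C\beta_0\lambda^{|A\cap B|}.
$$
Altogether,
$$
|\partial^*_p\Theta_n|\le C\big(S+\varepsilon^{-1/2}G+\beta_0T\big). \tag{10}
$$

*Deleting the step.* The steps are identically distributed, so $1-\Theta_{n-1}=\mathbb P(O^c)$. Subtract this from (7), and use that $u\le e^{-c_1}$ when $N\ge1$. This gives
$$
0\le\Theta_{n-1}-\Theta_n\le\tfrac12\mathbb E[u-\mathbf 1_{O^c}]+\beta T\le\tfrac12\big(G-(1-e^{-c_1})S\big)+\beta_0T .
$$
Hence
$$
S\le C(G+\beta_0T). \tag{11}
$$

Parametrise the segment by $[0,1]$. Then $p$ increases at speed at most $2\varepsilon$, $\kappa$ decreases at speed $q^H$, and $\beta$ and $\phi$ increase at speeds $\beta_0$ and $\phi_0$. By (8)–(11), the contribution of our step to the derivative is at most
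$$
C\varepsilon\big(S+\varepsilon^{-1/2}G+\beta_0T\big)-cG-\beta_0T\le(C\sqrt\varepsilon-c)G+(C\varepsilon-1)\beta_0T .
$$
This is non-positive for small $\varepsilon$. ∎

### 5.2 Renormalisation

It remains to prove survival at the second endpoint of the segment. We use [13, Theorem 8.2], in the form recalled in [4, Section 5.5].

**Theorem 9** (Geometric defects [13]). *There is $\delta\in(0,1)$ with the following property. Let $(\chi_j)_{j\ge0}$ be independent, with $\mathbb P(\chi_j\ge n)=\delta^n$ for all integers $n\ge0$. Given this sequence, open each edge from $(i,j)\in\mathbb N^2$ to $(i,j+1)$ or $(i+1,j+1)$ independently with probability $(1-\delta)^{1+\chi_j}$. Then, with positive probability, there is an infinite open path from $(0,0)$.*

**Proposition 10.** *If $\varepsilon$ is small enough, then $\inf_n\Theta_n(p_{\rm c}+\varepsilon,0,\beta_0,\phi_0)>0$.*

*Proof.* With positive probability the first step is a spreading, so we may start from $\Lambda$. Cut the sequence of steps into *epochs*, each ending with a spreading. The epochs are independent and identically distributed.

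For $i\ge0$, let $x_i=i\lceil5d\ell\rceil(\mathbf e_1-\mathbf e_2)$. Let *tube $i$* be $\{z:|\bar z-x_i|\le2d\ell\}$, and let $U_i$ be its intersection with $\mathbb L$. The tubes are disjoint. Moreover, $y+\Lambda\supset U_{i'}$ whenever $y\in U_i$ and $|i-i'|\le2$.

Say that tube $i$ is *traversed* in an epoch if some point of $U_i$ survives until the final spreading, using only crossings inside the tube. For $\iota\in\{0,1\}$, declare the edge from $(i,j)$ to $(i+\iota,j+1)$ open if tube $2i+\iota$ is traversed in epoch $j$. By induction, if there is an open path from $(0,0)$ to $(i,j)$, then our set contains $U_{2i}\cup U_{2i+1}$ at the start of epoch $j$. So it suffices to show that these edges percolate.

Given the types of all steps, the edges are independent. Those belonging to one epoch are open with a common probability $P$. Let $b$ and $g$ be the numbers of blocks and thinnings in that epoch, and put
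$$
J=\lceil\varepsilon^{-2}\ell^{d-1}\rceil,\qquad Z=g+\lfloor b/J\rfloor .
$$
We have $\mathbb P(g\ge n)\le(\beta_0/\phi_0)^n$ and $\mathbb P(b\ge n)=(1+2\phi_0)^{-n}\le e^{-\phi_0n}$. Since $\phi_0$ is a power of $\varepsilon$ and $\phi_0J\ge1/\varepsilon$, for small $\varepsilon$ and all $n\ge1$,
$$
\mathbb P(Z\ge n)\le(\beta_0/\phi_0)^{n/2}+e^{-n/(2\varepsilon)}\le\exp(-n\varepsilon^{-1/3}). \tag{12}
$$

We next bound $P$ in terms of $Z$. For small $\varepsilon$ we have $JH\le\varepsilon^{-3}\ell^{d-1}$. So if $Z=0$, Proposition 7 gives $P\ge1-\delta$.

For $Z\ge1$ we need a point-to-point bound. Let $1\le n\le J$. By Proposition 7, the tube of radius $\ell$ is crossed from level $0$ to level $nm$ with probability at least $1/2$. There are at most $C\ell^{2d-2}$ possible pairs of endpoints. After a translation, some site $z$ with $t(z)=nm$ is therefore reached from $0$, inside the tube of radius $2\ell$, with probability at least $\ell^{-2d}$.

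The $d$ vectors obtained by cyclically permuting the coordinates of $z$ sum to $nm\mathbf e=nh$. Concatenate the corresponding $d$ independent connections. This shows that $0$ is connected to $nh$ inside the tube of radius $2d\ell$ with probability at least $\ell^{-2d^2}$.

The blocks of the epoch can be split into at most $Z+1$ runs, each with at most $J$ blocks and no thinning between them. Require that $x_i$ is joined to itself through each run inside tube $i$, and that it is kept by each thinning. This gives
$$
P\ge\ell^{-2d^2(Z+1)}(1-\lambda)^{Z}.
$$
Combining the two cases, $P\ge(1-\delta)^{1+MZ}$, where $M=\lceil C\log(1/\varepsilon)\rceil$.

By (12), for small $\varepsilon$ and all $n\ge1$,
$$
\mathbb P(MZ\ge n)\le\exp(-n\varepsilon^{-1/3}/M)\le\delta^n .
$$
Our edges therefore dominate those of Theorem 9, and so they percolate. ∎

*Proof of Theorem 2(c).* Fix $\varepsilon$ small enough for Propositions 8 and 10. For every $p_0\in[p_{\rm c}-\varepsilon,p_{\rm c}]$, they give $\inf_n\Theta_n(p_0,q^H,0,0)>0$. So the block model of Section 3.1 survives with positive probability, and the enhanced model percolates at $p_0$. ∎

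## Appendix A Crossing tubes slightly above criticality

We prove Proposition 7. Apart from levels and positions, the notation of this appendix is independent of that used above.

### A.1 The planar case

For $d=2$ we use the box-crossing property [11, Theorem 1.3, Proposition 4.2, Remark 4.4]. It is written there for bonds; for the site version see [4, Section 5.4]. It gives $c>0$ such that, at $p_{\rm c}$ and for large $n$, the tube of radius $n^{1-c}$ is crossed from level $0$ to level $n$ with probability at least $c$.

Take $C_*>3/c$ and $n=\lceil\varepsilon^{-3}\ell\rceil$. Then $\ell/n^{1-c}\to\infty$. So the tube of radius $\ell$ contains a diverging number of disjoint translates of the thinner tube, and the proposition follows by independence.

### A.2 Seeds

Let $d\ge3$ and $p=p_{\rm c}+\varepsilon$. We follow the strategy of seeds and steering due to Bezuidenhout and Grimmett [7]. Their seeds are fully occupied boxes, which are too costly for a polynomial bound. Ours are sections of typical clusters at a suitably chosen scale.

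Positions lie in $V=\{x\in\mathbb R^d:\sum_i x_i=0\}$. The *cylinder* $B(x,r)$ is the set of sites $z$ with $|\bar z-x|<r$. Let $\mathcal F_n$ be generated by the variables at levels below $n$.

Under coordinate permutations $g$, the orbit of a unit vector of $V$ spans $V$ and has sum zero. By compactness, there is $\nu\in(0,1]$ such that
$$
\max_g\langle y,gu\rangle\ge\nu|y|\qquad\text{for all }y\in V\text{ and all unit }u\in V. \tag{13}
$$

Let $\pi(r)$ be the probability that the cluster of $0$ contains a site $z$ with $|\bar z|\ge r$. An infinite cluster almost surely leaves every cylinder. So Theorem 6 gives $\pi(r)\ge c\varepsilon$ for all $r$.

Let $K$ be a large constant, to be chosen in terms of $d$ only. Constants $c,C$ do not depend on $K$. Choose $\gamma\in(0,1/4]$ with $K^{-\gamma}\ge1-1/K$. Let $R$ maximise the upper semicontinuous function $\pi(r)r^\gamma$ on $[0,(2/(c\varepsilon))^{1/\gamma}]$, and put $\rho=R/K$. Then $\pi(R)R^\gamma\ge2\ge K^\gamma$, so $\rho\ge1$. By maximality,
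$$
\pi(R)\ge(1-1/K)\,\pi(\rho), \tag{14}
$$
$$
\pi(r)\le2\pi(\rho)\Big(\frac{\rho}{r\vee1}\Big)^{1/4}\qquad\text{for }0\le r\le\rho. \tag{15}
$$
For $r<1$, inequality (15) follows from $1\le\pi(R)R^\gamma$.

Let $x$ be the position of some site. Let $A$ be a set of sites on a common level, with positions within distance $2\rho$ of $x$. An open path from $A$ is *admissible* if all its sites except possibly the last lie in $B(x,R)$. Put $\eta=(2/K)^{1/d!}$.

For a unit vector $u\in V$, call $A$ a *$u$-seed with centre $x$* if, with probability at least $1-\eta$, some admissible path ends at a site $z$ with $\langle\bar z-x,u\rangle\ge\nu R$. This is a deterministic property of $(A,x)$, preserved by translations. A *seed* is a $u$-seed for some $u$.

Follow the cluster of a site $z$ up to the first level on which it has a site at distance at least $\rho$ from $z$. Let $E_u(z)$ be the event that this level exists, and that the cluster meets it in a $u$-seed with centre $\bar z$. This event depends only on variables in $B(\bar z,\rho)$ at levels at least $t(z)$.

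**Lemma 11.** *For all $z$ and $u$, we have $\mathbb P(E_u(z))\ge\pi(\rho)/(2\,d!)$.*

*Proof.* Take $z=0$. Let $\tau$ be the level just described, and $A$ the section of the cluster on that level. Let $Y$ be the conditional probability, given $\mathcal F_\tau$, that an admissible path from $A$ leaves $B(0,R)$. By (14),
$$
\mathbb E[(1-Y)\mathbf 1_{\tau<\infty}]=\pi(\rho)-\pi(R)\le\pi(\rho)/K .
$$
So, with probability at least $\pi(\rho)/2$, we have $\tau<\infty$ and $Y\ge1-2/K$.

By (13), the event defining $Y$ is contained in the union of the $d!$ increasing events in the definition of a $gu$-seed. If $Y\ge1-2/K$, the Harris inequality shows that one of them has probability at least $1-\eta$. Thus $\sum_g\mathbb P(E_{gu}(0))\ge\pi(\rho)/2$. By symmetry, all terms of this sum are equal. ∎

**Lemma 12** (Reproduction). *Let $A$ be a $u$-seed with centre $x$, and assign a unit vector $u(y)\in V$ to each $y\in V$. With probability at least $1-\eta-C/K$, some admissible path ends at a site $z$ such that $\langle\bar z-x,u\rangle\ge\nu R/2$ and $E_{u(\bar z)}(z)$ occurs.*

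*Proof.* Let $\mathcal I$ be the set of integers in $[\nu R/2,\nu R]$. For large $K$, we have $|\mathcal I|\ge\nu R/4$ and $2\rho<\nu R/2$.

For $i\in\mathcal I$, consider the endpoints $z$ of admissible paths with $\langle\bar z-x,u\rangle\ge i$. Let $z_i$ be one of lowest level, with ties broken by a fixed order. Let $T_i$ be its level, with $T_i=\infty$ if there is no such endpoint. The $T_i$ are non-decreasing stopping times. By minimality, $\langle\bar z_i-x,u\rangle<i+1$.

On $\{T_i<\infty\}$, put
$$
E_i=E_{u(\bar z_i)}(z_i),\qquad Y_i=\frac{\mathbf 1_{E_i}}{\mathbb P(E_i\mid\mathcal F_{T_i})}-1 .
$$
Put $Y_i=0$ otherwise. Lemma 11 bounds the denominator from below.

Let $i\le j$ and $r=(j-i-1)^+/2$. Condition on $\mathcal F_{T_j}$, on the event $T_j<\infty$. Then $z_i$ and $z_j$ are known, and $B(\bar z_i,r)$ and $B(\bar z_j,r)$ are disjoint.

If $r\ge\rho$, then $Y_j$ is conditionally centred and conditionally independent of $Y_i$. Hence $\mathbb E[Y_iY_j]=0$.

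If $r<\rho$, then on $E_i\cap E_j$ the clusters of $z_i$ and $z_j$ both reach distance $r$. For $z_j$ this has conditional probability $\pi(r)$, independently of the event for $z_i$. For $z_i$ it has probability $\pi(r)$ given $\mathcal F_{T_i}$. So, by (15),
$$
\mathbb E[Y_iY_j]\le1+C\frac{\pi(r)^2}{\pi(\rho)^2}\le C\Big(\frac{\rho}{1+j-i}\Big)^{1/2}.
$$

Summing over $i$ and $j$ gives $\mathbb E[(\sum_iY_i)^2]\le C\rho|\mathcal I|$. If all $T_i$ are finite and no $E_i$ occurs, then $\sum_iY_i=-|\mathcal I|$. By Markov's inequality, this has probability at most $C\rho/|\mathcal I|\le C/K$. Finally, since $A$ is a $u$-seed, all $T_i$ are finite with probability at least $1-\eta$. ∎

### A.3 Steering

Put $M=5R/\nu$ and $\eta'=(1+225/\nu^2)(\eta+C/K)$, with $C$ as in Lemma 12. Note that $\eta'\to0$ as $K\to\infty$.

**Lemma 13.** *Let $A$ be a seed with centre within distance $2M$ of $w\in V$. With probability at least $1-\eta'$, there is a seed on a higher level, with centre within distance $M$ of $w$, all of whose sites are reached from $A$ by open paths in $B(w,4M)$.*

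*Proof.* Let $u(y)$ point from $y$ towards $w$, with $u(w)$ arbitrary. Apply Lemma 12 repeatedly, each time continuing from a new seed of lowest level. That level is a stopping time, so each application succeeds with conditional probability at least $1-\eta-C/K$. Stop as soon as a new centre is within distance $M$ of $w$.

Each application moves the centre by at most $2R$, and uses paths within distance $3R<M$ of the old centre. After the first one, the centre is within $3M$ of $w$ and the seed points towards $w$. From then on, if the centre $x$ satisfies $|x-w|\ge M$, the next centre $y$ satisfies
$$
|y-w|^2\le|x-w|^2-\nu RM+4R^2=|x-w|^2-R^2 .
$$
So at most $1+9M^2/R^2=1+225/\nu^2$ applications are needed. ∎

*Proof of Proposition 7 for $d\ge3$.* Let $L,J\ge1$ be integers, and let $f_1,f_2\in V$ be orthonormal. Fold the grid $\{0,\dots,L\}\times\{0,\dots,J\}$ into $V$ by
$$
w(i,j)=M\big(if_1+\operatorname{dist}(j,2L\mathbb Z)f_2\big).
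$$
Neighbouring vertices have images at distance $M$.

We give seeds to vertices, revealing the configuration level by level. Each vertex $v$ of the bottom row receives a seed on level $0$, with centre within $M$ of $w(v)$. For large $K$ such seeds exist, by Lemma 11 and translation.

Once a vertex $v$ has a seed, it makes the attempt of Lemma 13 towards $w(v')$ for each neighbour $v'$. A vertex without a seed receives the first one produced for it, with ties broken by a fixed rule. The level $T_v$ of the seed of $v$ is a stopping time.

Say that $v$ *fails* if it receives a seed and one of its attempts never succeeds. Given $\mathcal F_{T_v}$, this has probability at most $4\eta'$, and depends only on the variables in $B(w(v),5M)$. We claim that, for any $n$ vertices for which these cylinders are disjoint,
$$
\mathbb P(\text{all $n$ vertices fail})\le(4\eta')^n. \tag{16}
$$

To see this, put $X_v(l)=4\eta'$ if $T_v>l$, and $X_v(l)=\mathbb P(v\text{ fails}\mid\mathcal F_l)$ otherwise. If $T_v>l$, then $X_v(l+1)\le X_v(l)$. Given $\mathcal F_l$, the variables $X_v(l+1)$ with $T_v\le l$ depend on disjoint cylinders, so they are independent, with means $X_v(l)$. Hence $\prod_vX_v(l)$ is a non-negative supermartingale. It starts at most at $(4\eta')^n$ and, by Lévy's zero–one law, tends to $1$ when all the vertices fail. This proves (16).

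Suppose that no vertex of the top row receives a seed. Then a self-avoiding dual path crosses the grid from left to right, and each of its edges separates a vertex with a seed from one without. The former vertex has failed.

Take the first $L$ edges of this path, and a failed vertex next to each. There are at most $J6^L$ choices. Each gives at least $L/4$ distinct vertices. These lie in at most $L+1$ consecutive rows, on which $w$ is at most two-to-one. So at least $L/(8\cdot21^2)$ of them have disjoint cylinders. By (16), for $K$ large enough, the top row receives a seed with probability at least $1-J2^{-L}$.

A seed of the top row lies on a level at least $J$, because each seed is higher than the one that produced it. It is non-empty, and is reached from level $0$ by an open path in $B(0,(2L+5)M)$.

Finally, take $L=\lceil1/\varepsilon\rceil$, $C_*=2+1/\gamma$ and $J=\lceil\varepsilon^{-3}\ell^{d-1}\rceil$. Since $R\le(2/(c\varepsilon))^{1/\gamma}$, we have $(2L+5)M\le\ell$ for small $\varepsilon$. Also $J2^{-L}\to0$, which completes the proof. ∎
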